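# Detecting characteristic classes of odd-dimensional manifold bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Galatius and Randal-Williams showed that, for even $d$, every non-zero cohomology class of $\Omega^\infty_0\mathbf{MTSO}(d)$ is non-zero on some bundle of closed oriented $d$-manifolds. For odd $d$ this is false, and the detected classes were known only rationally. We determine them for every odd $d\ge 7$ and all coefficients in which $2$ is invertible. A class is detected exactly when it is non-zero on the homotopy fibre of the family signature. The main tool is a stable homological stability theorem for odd-dimensional manifolds with fixed boundary.

## 1. Introduction

A *bundle* is a smooth bundle $\pi\colon E\to B$ of closed oriented $d$-manifolds over a compact base. Let $\mathbf{MTSO}(d)$ be the Thom spectrum of the inverse of the universal bundle over $BSO(d)$. The parametrised Pontryagin–Thom construction, translated to the base component, gives a map
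$$\bar\alpha_\pi\colon B\to \mathcal X:=\Omega^\infty_0\mathbf{MTSO}(d).$$
A class $c\in H^*(\mathcal X;k)$ is *detected* if $\bar\alpha_\pi^*c\neq0$ for some bundle $\pi$.

### Previous results

* **Even $d$.** Galatius and Randal-Williams [GR1, Theorem 1.1] proved that for $d\ne4$ every non-zero class is detected, for any $k$, with fibres in any prescribed bordism class. Their later theorem [GR3, Theorem 1.5] gives detection for $d=4$ too.
* **Odd $d$, rational coefficients.** Ebert [E1, E2] proved that the undetected classes form the ideal generated by the classes $\kappa_{L_i}$, where $L_i$ are the Hirzebruch classes.
* **Odd $d$, other coefficients.** Ebert [E1] showed that the family index of the odd signature operator vanishes in $K^1(B)$. Randal-Williams [R] proved versions of this in $KO[\frac12]$ and in $L$-theory. These give necessary conditions for detection.

There is also work on stable moduli spaces in odd dimensions. It concerns handlebodies and triads whose boundary is only partly fixed [BP, L], an infinite loop space model for highly connected manifolds [HP], and rational calculations in a range of degrees [ER]. To my knowledge, the detection question with non-rational coefficients has remained open in odd dimensions.

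### New results

Put $\Lambda=\mathbb Z[\frac12]$. Sullivan's orientation, which is the signature on homotopy groups, gives a map of spectra
$$\sigma\colon \mathbf{MTSO}(d)\to\Sigma^{-d}\mathbf{MSO}\to\Sigma^{-d}KO[\tfrac12].$$
Let $j\colon\mathcal F\to\mathcal X$ be the base component of the homotopy fibre of $\mathcal X\to\Omega^{\infty+d}KO[\frac12]$.

**Theorem A.** *Let $d=2n+1\ge7$, let $k$ be a $\Lambda$-module, and let $c\in H^*(\mathcal X;k)$. Then $c$ is detected if and only if $j^*c\ne0$. In that case, for any $f\in\Omega_d^{SO}$, it is detected by a bundle $E\to B$ over a closed oriented manifold such that:*

1. *the fibres are simply connected and lie in the bordism class $f$;*
2. *there is a trivial subbundle $B\times M\subset E$ of compact $d$-manifolds such that $(M,\partial M)$ and $(E,B\times M)$ are $(n-1)$-connected and the Gauss map $M\to BSO$ is $n$-connected.*

Conditions 1 and 2 give the same control over the detecting bundle as in [GR1]. The case $k=\mathbb Q$ recovers Ebert's answer. We deduce Theorem A from a realisation theorem.

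**Theorem B.** *Let $d\geq 7$ be odd and let $h_*$ be a homology theory, represented by a spectrum, in which $2$ is invertible. A class in $h_*(\mathcal X)$ has the form $(\bar\alpha_\pi)_*z$ for some bundle $\pi$ and some $z\in h_*(B)$ if and only if it lies in the image of $h_*(\mathcal F)$. The bundle can be chosen as in Theorem A.*

Here are two concrete consequences, again for odd $d\ge7$.

**Corollary C.** *For an odd prime $p$, the ideal of undetected classes in $H^*(\mathcal X;\mathbb F_p)$ is generated by primitive classes of odd degree. It contains no non-zero primitive class of even degree.*

**Corollary D.** *For $m\ge1$ and $e\in\Omega^{SO}_{d+m}$, the following are equivalent.*

* *Some $2^Ne$ contains the total space of a bundle of $d$-manifolds over a closed stably parallelisable $m$-manifold.*
* *The signature of $e$ is zero, and some $2^Ne$ contains a manifold whose tangent bundle is stably isomorphic to a vector bundle of rank $d$.*

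The prime $2$ and the dimensions $d=1,3,5$ are not treated here.

The main geometric ingredient is the following. Let $U=S^n\times S^{n+1}$. For a compact connected oriented $(2n+1)$-manifold $V$ with non-empty connected boundary, put
$$\mathcal H(V)=\operatorname*{colim}_{r\to\infty}H_*\big(B\mathrm{Diff}_\partial(V\#rU);\mathbb Z\big).$$

**Theorem E.** *For $n\ge3$, extension by the identity induces an isomorphism*
$$\mathcal H(V)\to\mathcal H\big(V\natural(S^n\times D^{n+1})\big).$$

This is an odd-dimensional counterpart, for trivial $n$-handles, of the stable homological stability theorem of [GR3].

### Outline

As in [E2], we approach odd dimensions through mapping tori. Away from $2$, the space $\mathcal X$ is a retract of the loop space of $\Omega^\infty\mathbf{MTSO}(2n)$. However, bundles of $2n$-manifolds approximate $\Omega^\infty\mathbf{MTSO}(2n)$ only in homology, and homology equivalences cannot be looped.

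We therefore enlarge the diffeomorphism group of a $2n$-manifold to a monoid of self-cobordisms. By Theorem E, its classifying space is built from that of an arithmetic group by principal fibrations. It follows that the only obstruction to looping lies in the hermitian $K$-theory of $\mathbb Z$. Away from $2$ this obstruction reduces to the signature.

Throughout, $n\ge3$, manifolds are smooth and oriented, corners are smoothed, and $I=[0,1]$.

## 2. Stable homological stability

For a closed connected $2n$-manifold $P$, let $\mathcal N(P)=\coprod_W B\mathrm{Diff}_\partial(W)$. Here $W$ runs over compact connected manifolds with boundary $P$, up to diffeomorphism relative to $P$. Self-cobordisms of $P$ act on $H_*(\mathcal N(P))$ by gluing.

Let $e_0=(P\times I)\#U$. Gluing on $e_0$ commutes up to homotopy with gluing on any connected cobordism, because the connected summand can be slid along an arc.

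For an embedding $x\colon S^n\times D^n\to P$, let $e_x$ be obtained from $P\times I$ by surgery on $x(S^n\times0)\times\frac12$ with the product framing. Let $R$ be the trace of surgery on $x$, and let $\bar R$ be $R$ read backwards. The two handles of $R\cup\bar R$ join to form a copy of $D^{n+1}\times S^n$, so
$$e_x\cong R\cup\bar R. \tag{2.1}$$
The same holds for several disjoint embeddings at once.

**Proposition 2.1.** *Suppose that $\partial W=P$ and that $x$ extends to a proper embedding $D^{n+1}\times D^n\to W$. For every $z\in H_*(B\mathrm{Diff}_\partial(W))$ there is an $m$ such that $(e_x-e_0)^mz=0$ in $H_*(\mathcal N(P))$.*

*Proof of Theorem E, assuming Proposition 2.1.* Write $W=V\natural(S^n\times D^{n+1})=V\cup\bar R$, where $\bar R$ consists of one trivial $n$-handle. Let $x$ be its framed belt sphere, which bounds the cocore.

Gluing on $\bar R$ and then $R$ is $e_0$. Gluing on $R$ and then $\bar R$ is $e_x$, by (2.1). In particular $e_x$ takes $W\#rU$ to $W\#(r+1)U$.

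Now invert $e_0$. By Proposition 2.1, applied to each $W\#rU$, the endomorphism $e_xe_0^{-1}-1$ of $\mathcal H(W)$ is locally nilpotent. So $e_x$ becomes invertible. Both composites of $R$ and $\bar R$ are then invertible, so $\bar R$ induces an isomorphism. ∎

### Spanning discs

Put $\widehat W=W\cup P\times[0,\infty)$. Choose distinct points $v_1,v_2,\ldots$ in the interior of $D^n$, and set
$$x_l=x(S^n\times v_l)\times\{l-\tfrac12\},\qquad \Delta_l=(D^{n+1}\times v_l)\cup \big(x(S^n\times v_l)\times[0,l-\tfrac12]\big).$$
The spheres $x_l$ form a locally finite link. Each $\Delta_l$ is a normally framed disc with boundary $x_l$; fix a parametrisation of it.

A *disc with label $l$* is a normally framed embedding $D^{n+1}\to\widehat W$ which agrees with $\Delta_l$ near the boundary and misses $x_{l'}$ for all $l'\ne l$.

**Lemma 2.2.** *Let $D_1,\dots,D_r$ be pairwise transverse discs with distinct labels, and let $l$ be another label. Then there is a disc with label $l$ disjoint from all the $D_i$.*

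*Proof.* Start with $D=\Delta_l$. Suppose inductively that $D$ misses $D_1,\dots,D_{i-1}$, and perturb it to be transverse to $D_i$. The sets
$$J=D\cap D_i,\qquad J'=D_i\cap(D_1\cup\dots\cup D_{i-1})$$
are disjoint. Each is a finite union of smooth circles in the interior of $D_i$.

Identify $D_i$ with the unit disc in $\mathbb R^{n+1}$. The union of the lines meeting both $J$ and $J'$ is the smooth image of a $3$-manifold. It has measure zero because $n+1\ge4$. Choose an interior point $o\notin J$ on none of these lines. Let $J^+$ be the compact set swept out by moving $J$ radially away from $o$ until it reaches $\partial D_i$. Then $J^+$ misses $J'$.

Extend $D_i$ to a slightly larger open disc, with a product tubular neighbourhood. On this neighbourhood take the radial vector field centred at $o$ in the disc direction. Multiply it by a non-negative function which is positive on $J^+$ and has compact support close to $J^+$. We may assume that the support misses $D_1,\dots,D_{i-1}$ and every link component other than $\partial D_i$.

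The flow carries $J$ out of $D_i$ in finite time, and it carries no point into $D_i$. It therefore moves $D$, with its framing, to a disc with label $l$ that misses $D_1,\dots,D_i$. ∎

Now let $X$ be a finite simplicial complex carrying a $W$-bundle with trivialised boundary. The link, and the germs of the $\Delta_l$ along it, make sense in each extended fibre $\widehat W_b$.

A *local disc* is a family of discs over an open subset of $X$ which is constant in some local trivialisation compatible with the boundary. For $b\in X$, let $\mathcal S_b$ be the simplicial complex whose vertices are the local discs defined at $b$. A finite set of vertices spans a simplex if the discs are pairwise disjoint in $\widehat W_b$. Every disc in $\widehat W_b$ extends to a local disc.

**Lemma 2.3.** *The complex $\mathcal S_b$ is contractible.*

*Proof.* It is non-empty. Let $L$ be a finite subcomplex. For each simplex $\tau$ of $L$, in order of increasing dimension, choose a vertex $w_\tau$ with the following properties in $\widehat W_b$.

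* Its label differs from those of all vertices of $L$ and all previously chosen vertices.
* Its disc is transverse to the discs of all those vertices.
* Its disc misses the discs of the vertices of $\tau$, and those of $w_{\tau'}$ for $\tau'\subsetneq\tau$.

The discs to be avoided in the third condition have distinct labels and are pairwise transverse. So Lemma 2.2 gives the first and third conditions, and a small perturbation gives the second. By Lemma 2.2 again, there is a vertex adjacent to every $w_\tau$.

The assignment $\tau\mapsto w_\tau$ is a simplicial map from the barycentric subdivision of $L$ to $\mathcal S_b$. It is null-homotopic, since its image lies in the star of a vertex. It is also homotopic to the inclusion of $L$. Indeed, $L\times I$ has a triangulation whose maximal simplices have the form
$$\tau_0*\{\hat\tau_1,\dots,\hat\tau_r\},\qquad \tau_0\subseteq\tau_1\subsetneq\dots\subsetneq\tau_r,$$
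with $\tau_0$ at level $0$ and the barycentres $\hat\tau_i$ at level $1$. Each of these maps to a simplex of $\mathcal S_b$. ∎

**Lemma 2.4.** *After subdivision, $X$ is a finite union of subcomplexes $X_l$, each carrying a family $D_l$ of discs with label $l$, such that $D_l$ and $D_{l'}$ are disjoint over $X_l\cap X_{l'}$ for $l\neq l'$. On each component of $X_l$, the family is the restriction of a local disc.*

*Proof.* We first construct a continuous map $s$ from $X$ to a finite subcomplex of $\bigcup_b\mathcal S_b$ with $s(b)\in\mathcal S_b$ for all $b$. This is a standard selection argument; compare [U]. Note that a finite subcomplex of $\mathcal S_b$ lies in $\mathcal S_{b'}$ for all $b'$ near $b$.

For $r=0,\dots,\dim X$ we choose finitely many compact sets $A^r_\nu$ whose interiors cover $X$, and finite complexes $L^r_\nu$ contained in $\mathcal S_b$ for all $b\in A^r_\nu$. Write
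$$L^r(b)=\bigcup_{A^r_\nu\ni b}L^r_\nu,\qquad L^{-1}(b)=\emptyset.$$
Since the $A^r_\nu$ are closed, $L^r(b')\subset L^r(b)$ for $b'$ near $b$.

Suppose stage $r-1$ is given, and let $b\in X$. By Lemma 2.3 there is a non-empty finite $L\subset\mathcal S_b$ which contains $L^{r-1}(b)$ and in which $L^{r-1}(b)$ is null-homotopic. Choose a compact neighbourhood $A$ of $b$ such that $L^{r-1}(b')\subset L^{r-1}(b)$ and $L\subset\mathcal S_{b'}$ for all $b'\in A$. Finitely many of these pairs $(A,L)$ form stage $r$.

Subdivide $X$ so that each $r$-simplex $\tau$ lies in some $A^r_{\nu(\tau)}$. Define $s$ over the skeleta so that $s(\tau)\subset L^r_{\nu(\tau)}$. This is possible because $s(\partial\tau)\subset L^{r-1}(b)$, where $b$ is the point used to choose $A^r_{\nu(\tau)}$.

For each vertex $v$, consider the open set where the $v$-coordinate of $s$ is positive. Finitely many of these sets are non-empty, and they cover $X$. After subdividing again, shrink them to subcomplexes $X_v$ which still cover $X$. For $v\ne v'$, the two local discs are disjoint over $X_v\cap X_{v'}$. In particular this intersection is empty if they have the same label. Let $X_l$ be the disjoint union of the $X_v$ with label $l$. ∎

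### Proof of Proposition 2.1

The argument is modelled on the cup-length bound for Lusternik–Schnirelmann category. Represent $z$ by a cycle on a finite complex $X$ carrying a $W$-bundle, and apply Lemma 2.4. Choose $m$ so large that all the discs lie below level $m$ of the collar. We use the labels $1,\dots,m$, allowing some $X_l$ to be empty.

Fix a point $u_0\in S^n$, and define $\psi_t\colon D^{n+1}\to D^{n+1}$ by
$$\psi_t(u)=u_0+(1-t+t\epsilon)(u-u_0).$$
For small $\epsilon>0$, we have $D_l\psi_1=\Delta_l\psi_1$. By compactness, we may also assume that this small disc lies in $P\times(l-1,l)$ and misses all the chosen discs with other labels.

Consider the finite complex
$$T=\{(b,t)\in X\times I^m:\ \text{for each } l,\ b\in X_l\text{ or }t_l\in\{0,1\}\}.$$
For $(b,t)\in T$, define an $m$-component link in $\widehat W_b$ as follows. Its $l$th component is the boundary of $D_l(b)\psi_{t_l}$ if $b\in X_l$, and the boundary of $\Delta_l\psi_{t_l}$ if $t_l\in\{0,1\}$. These definitions agree when both apply. The components are disjoint by our choices. Each is framed by the outward normal in the disc together with the framing of the disc.

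Cut off the collar at level $m$ and perform fibrewise surgery on this link. This gives a map $T\to\mathcal N(P)$. On $X\times\{t\}$, with $t\in\{0,1\}^m$, it is obtained from the original family by gluing on $e_x$ for each $t_l=0$ and $e_0$ for each $t_l=1$. Hence $(e_x-e_0)^mz$ is the image of the cycle
$$z\otimes([0]-[1])^{\otimes m}\in C_*(T).$$

We show that this cycle bounds. For a simplex $\tau$ of $X$, put $I_l(\tau)=I$ if $\tau\subset X_l$, and $I_l(\tau)=\{0,1\}$ otherwise. Write $\widetilde C_*$ for the kernel of the augmentation on cellular chains. The cycle lies in the subcomplex
$$\bigoplus_\tau\ \tau\otimes\bigotimes_{l=1}^m\widetilde C_*(I_l(\tau))\ \subset\ C_*(T).$$
Filter this subcomplex by $\dim\tau$. Each $\tau$ lies in some $X_l$, so each summand of the associated graded has a contractible tensor factor. The subcomplex is therefore acyclic. ∎

## 3. A monoid of self-cobordisms

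### The $2n$-manifolds

**Lemma 3.1.** *There is a compact simply connected $(2n-1)$-manifold $Q$, built from handles of index at most $n$, whose Gauss map $Q\to BSO$ is $n$-connected after inverting $2$. If $n$ is odd, we may also assume that $Q\times I$ contains an embedded $n$-sphere with normal bundle $TS^n$.*

*Proof.* We may work with the normal Gauss map. The homology $H_*(BSO;\Lambda)$ is free and concentrated in degrees divisible by $4$. Starting from a disc, we attach handles of index $i=4,8,\ldots\le n$, so that after stage $i$ the Gauss map is an isomorphism on $H_{\le i}(-;\Lambda)$.

Let $V$ be the manifold before stage $i$. The inclusion $\partial V\to V$ is $(n+2)$-connected. By the Hurewicz theorem,
$$\pi_i(BSO,\partial V)\otimes\Lambda\cong H_i(BSO;\Lambda).$$
Choose elements of $\pi_i(BSO,\partial V)$ giving a basis. They determine regular homotopy classes of framed immersions $S^{i-1}\to\partial V$ [W, Theorem 1.1].

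If $i<n$, general position makes these disjoint embeddings. If $i=n$, then $H_{n-1}(\partial V)=0$. So all intersection numbers vanish, and the self-intersection number is a homomorphism to $\mathbb Z/2$. Double the chosen elements and apply the Whitney trick to obtain disjoint embeddings. In either case, attaching handles along them completes stage $i$.

Finally, if $n$ is odd, write $TS^n\cong\eta\oplus\mathbb R$ and take the boundary connected sum with the disc bundle of $\eta$. ∎

Let $W_{g,1}$ be $\#^g(S^n\times S^n)$ with an open disc removed. Put
$$M_0=Q\times[0,1],\qquad M_g=M_0\natural W_{g,1},$$
where the sum is formed in $Q\times\{1\}$. Then $H_n(M_g)=H_n(M_0)\oplus H_g$, where $H_g=H_n(W_{g,1})$ is hyperbolic and $H_n(M_0)$ is the radical of the intersection form.

Let $G_g$ be the isometry group of $H_g$. It is $O_{g,g}(\mathbb Z)$ for even $n$ and $Sp_{2g}(\mathbb Z)$ for odd $n$. The action on homology modulo the radical gives a homomorphism
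$$\rho\colon\pi_0\mathrm{Diff}_\partial(M_g)\to G_g.$$

This homomorphism is surjective. For even $n$, the diffeomorphisms of $W_{g,1}$ suffice [K]. For odd $n$, each $v\in H_g$ is represented by an embedded sphere whose normal bundle is stably trivial, hence either trivial or $TS^n$. In the first case, tube it to the sphere of Lemma 3.1. The Dehn twist in the resulting sphere induces the transvection in $v$, and transvections generate $Sp_{2g}(\mathbb Z)$.

### The monoids

For a compact $2n$-manifold $N$, let $\mathcal D(N)$ be the topological monoid of self-cobordisms of $N$ that are products near $\partial N\times I$. Its components are spaces $B\mathrm{Diff}_\partial(W)$. Mapping cylinders give a homomorphism $\varphi\mapsto C_\varphi$ from $\pi_0\mathrm{Diff}_\partial(N)$ to the units of $\pi_0\mathcal D(N)$.

A codimension-zero embedding $N\to N'$ induces a homomorphism $\mathcal D(N)\to\mathcal D(N')$, by extending cobordisms by a product. Isotopic embeddings induce homotopic homomorphisms. Two embeddings with disjoint images induce a homomorphism from the product of the two monoids. Homomorphisms are understood here as maps of $A_\infty$-spaces.

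Let $\mathcal D_0\subset\mathcal D(M_0)$ be the submonoid of those $C$ for which the inclusion $M_0\to C$ is $(n-1)$-connected. The two end inclusions are homotopic, because $M_0$ deforms into its boundary. Let
$$\varepsilon\colon\mathcal D_0\to\mathcal D(M_g)$$
be induced by $M_0\subset M_g$.

Shrink $M_0$ towards $Q\times\{0\}$, and push $M_g$ away from $Q\times\{0\}$. This gives disjoint embeddings of $M_0$ and $M_g$ in $M_g$, isotopic to the inclusion and the identity respectively. We obtain a homomorphism
$$\mu\colon\mathcal D_0\times\mathcal D(M_g)\to\mathcal D(M_g) \tag{3.1}$$
whose restrictions to the factors are homotopic to $\varepsilon$ and the identity. In particular the image of $\varepsilon$ is central up to homotopy.

Define $\mathcal D_g\subset\mathcal D(M_g)$ to be the union of the components $C_\varphi\cdot\varepsilon(C)$, for $\varphi\in\mathrm{Diff}_\partial(M_g)$ and $C\in\mathcal D_0$. It is a submonoid, and (3.1) restricts to it.

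**Lemma 3.2.** *We have $\rho(\varphi)=1$ if and only if $C_\varphi\cdot\varepsilon(C)=\varepsilon(C')$ in $\pi_0\mathcal D_g$ for some $C,C'\in\mathcal D_0$.*

*Proof.* We have $H_n(\varepsilon(C))=H_n(C)\oplus H_g$. In $\varepsilon(C')$, the two boundary copies of each $a\in H_g$ are homologous. In $C_\varphi\cdot\varepsilon(C)$, this can happen only if $\rho(\varphi)=1$. This proves one direction.

Conversely, suppose that $\rho(\varphi)=1$. Let $c_1,\dots,c_{2g}$ be the cocores of the $n$-handles of $W_{g,1}$. The manifold $M_g\times I$ is obtained from $M_0\times I$ by attaching $n$-handles with belt spheres $y_i=\partial(c_i\times I)$. These framed spheres lie in the boundary of every self-cobordism of $M_g$.

*Step 1: making the $y_i$ null-homotopic.* Closing up $c_i$ in $\partial W_{g,1}$ gives a sphere homotopic, up to sign, to the core sphere $a_i$ of the dual handle. Thus in $C_\varphi\simeq M_g$ the sphere $y_i$ represents, up to sign,
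$$r_i=\varphi_*a_i-a_i\in\pi_n(M_g).$$
(With the opposite convention for mapping cylinders, replace $\varphi$ by $\varphi^{-1}$.) The homology class of $r_i$ lies in the radical $H_n(M_0)$.

The embedded spheres $\varphi(a_i)$ and $a_i$ have trivial normal bundles and zero intersection number. Make them disjoint by the Whitney trick and tube them together. This represents $r_i$ by an embedded sphere with trivial normal bundle. It has zero intersection number with every cocore, so the Whitney trick moves it into $M_0$.

Let $C_i\in\mathcal D_0$ be obtained from $M_0\times I$ by surgery on this sphere at level $\frac12$, with a product framing. The class $r_i$ dies in $C_i$. In $C=C_1\cdots C_{2g}$, all the intermediate inclusions of $M_0$ are homotopic, so all the $r_i$ die. Hence every $y_i$ is null-homotopic in the simply connected manifold $W=C_\varphi\cdot\varepsilon(C)$.

*Step 2: engulfing.* Push the link $\bigsqcup y_i$ into the interior of $W$. We claim that it lies in a ball; this is a simple case of Stallings–Zeeman engulfing.

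A generic homotopy from a link in a ball to our link is an isotopy apart from finitely many crossing changes. A crossing change takes place near an arc with endpoints on the link. The complement of the link is simply connected. So if the link lies in a ball, the arc can be isotoped into that ball while fixing the link. The property of lying in some ball is therefore preserved by crossing changes, which proves the claim.

*Step 3: surgery.* By Step 2, surgery on the framed link gives $W\#\Sigma$, where $\Sigma$ is obtained from $S^{2n+1}$ by surgeries on $n$-spheres. In particular $\Sigma$ is $(n-1)$-connected.

By (2.1), the same manifold is $W\cup R\cup\bar R$, where $R$ is the trace of surgery on the $y_i$ in $\partial W$. Now $C'=W\cup R$ is a self-cobordism of $M_0$, and gluing on $\bar R$ is the map $\varepsilon$. Thus
$$C_\varphi\cdot\varepsilon(C\#\Sigma)=\varepsilon(C').$$
The inclusion $M_g\to W\#\Sigma$ is $(n-1)$-connected. The maps $M_0\to M_g$ and $C'\to\varepsilon(C')$ are isomorphisms on homotopy groups below degree $n$. Hence $C'\in\mathcal D_0$. ∎

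By Lemma 3.2, the formula $C_\varphi\cdot\varepsilon(C)\mapsto\rho(\varphi)$ defines a homomorphism $\pi_0\mathcal D_g\to G_g$. Put
$$Z=\operatorname*{hocolim}_g B\mathcal D_g,\qquad G=\operatorname*{colim}_gG_g.$$
We obtain a surjection $\rho\colon\pi_1Z\to G$, and hence a map $Z\to BG$.

We use the group completion theorem [MS]. It says that $H_*(\mathcal D)[\pi_0^{-1}]\cong H_*(\Omega B\mathcal D)$ whenever this localisation can be formed by right fractions. The hypothesis holds for $\mathcal D_g$, since each component is the product of a unit and a central element.

Explicitly, choose a sequence in which every element of the countable monoid $\pi_0\mathcal D_0$ occurs infinitely often. Let $V_r$ be the product of its first $r$ terms. Then
$$\operatorname*{hocolim}_r B\mathrm{Diff}_\partial(\varepsilon(V_r))\to\Omega_0B\mathcal D_g \tag{3.2}$$
is a homology equivalence.

**Proposition 3.3.** *The map $\Omega_0B\mathcal D_0\to\Omega_0Z$ is a weak equivalence. The group $\pi_1Z$ acts trivially on $\pi_kZ$ for $k\ge2$, and the kernel of $\rho\colon\pi_1Z\to G$ is central.*

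*Proof.* The element $(M_0\times I)\#U$ occurs infinitely often in the sequence. So (3.2) gives
$$H_*(\Omega_0B\mathcal D_g)\cong\operatorname*{colim}_r\mathcal H(\varepsilon(V_r)).$$
The manifold $W_{g,1}\times I$ is a boundary connected sum of $2g$ copies of $S^n\times D^{n+1}$. By Theorem E, each map $\mathcal H(V_r)\to\mathcal H(\varepsilon(V_r))$ is an isomorphism. Thus $\Omega_0B\mathcal D_0\to\Omega_0B\mathcal D_g$ is a homology equivalence between simple spaces, hence a weak equivalence.

The map $B\mu\colon B\mathcal D_0\times B\mathcal D_g\to B\mathcal D_g$ shows that $\pi_1B\mathcal D_g$ acts trivially on the image of $\pi_kB\mathcal D_0$ for every $k\ge1$. For $k\ge2$, this image is all of $\pi_kB\mathcal D_g$.

The group $\pi_1B\mathcal D_g$ is the group completion of $\pi_0\mathcal D_g$. By Lemma 3.2, the image of $\pi_1B\mathcal D_0$ in it is the kernel of $\rho$. Now pass to the colimit over $g$. ∎

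## 4. Lifting loops with zero signature

Let $d=2n+1$ and $\mathcal Y=\Omega_0^\infty\Sigma\mathbf{MTSO}(d)$, so that $\Omega_0\mathcal Y=\mathcal X$. Let
$$q\colon\mathbf{MTSO}(2n)\to\Sigma\mathbf{MTSO}(2n+1)$$
be the stabilisation map. It is compatible with the signature maps $\sigma$.

For maps $u,v$ to an infinite loop space, write $u\equiv v$ if they become homotopic on every finite complex mapping to their source. This depends only on the adjoint maps from the suspension spectrum. It can therefore be checked after precomposing with a homology equivalence. If $2$ is inverted in the target, a $\Lambda$-homology equivalence suffices.

### Pontryagin–Thom maps

Put $\mathcal M=\operatorname*{hocolim}_gB\mathrm{Diff}_\partial(M_g)$. Let $M_0\to B_\theta\xrightarrow{\theta}BSO(2n)$ be the $n$th Moore–Postnikov factorisation of the Gauss map, and put $\mathcal E=\Omega_0^\infty\mathbf{MT}\theta$.

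The maps $M_g\to B_\theta$ are $n$-connected. Since $(M_g,\partial M_g)$ is $(n-1)$-connected, the space of $\theta$-structures on $M_g$ relative to its boundary is contractible. In this situation [GR3, Theorem 1.5] states that the Pontryagin–Thom map
$$a\colon\mathcal M\to\mathcal E$$
is acyclic.

By Lemma 3.1, $\theta$ is an equivalence after inverting $2$. So
$$\mathcal E[\tfrac12]\simeq\Omega_0^\infty\mathbf{MTSO}(2n)[\tfrac12].$$
We also write $q$ for the induced map $\mathcal E\to\mathcal Y$.

Consider the cobordism category with object space $B\mathrm{Diff}_\partial(M_g)$, whose morphisms are the cobordisms isomorphic to those in $\mathcal D_g$. Its object space is connected and its source–target map is a fibration, so its classifying space is equivalent to $B\mathcal D_g$. We use this model for $Z$. The inclusion of objects then gives a map $i\colon\mathcal M\to Z$, which sends a mapping class to its mapping cylinder.

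Closing up with $-M_0$ maps this category to the oriented $d$-dimensional cobordism category. The Pontryagin–Thom construction [GMTW], followed by translation, gives maps $B\mathcal D_g\to\mathcal Y$. Changing the fixed manifold used to close up changes the construction only by a translation. These maps are therefore compatible up to homotopy as $g$ varies, and they define
$$\beta\colon Z\to\mathcal Y.$$
Restricting the construction to objects and to morphisms gives two standard properties; see also [GR2, §1.3].

* **(P1)** We have $\beta i\equiv qa$.
* **(P2)** For $C\in\mathcal D_0$, the composite $B\mathrm{Diff}_\partial(C)\to\Omega Z\to\Omega\mathcal Y$ is, up to translation, the Pontryagin–Thom map of the universal $C$-bundle closed up with any fixed manifold.

### The plus construction

The space $BG^+$ is an infinite loop space. It is the base component of the Grothendieck–Witt space of quadratic forms over $\mathbb Z$ for even $n$, and of symplectic forms for odd $n$. The next lemma uses the principle behind plus-constructive fibrations [B].

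**Lemma 4.1.** *There is a map $\bar\rho\colon\mathcal E\to BG^+$ such that $\bar\rho a$ is induced by $\rho$, with the following property. If $X$ is a finite complex and $x\colon\Sigma X\to\mathcal E$ has $\bar\rho x$ null-homotopic, then $qx$ factors through $\beta$ up to homotopy.*

*Proof.* By Proposition 3.3, the Postnikov tower of $Z$ over $BG$ consists of principal fibrations. Its first stage is a central extension, and all its $k$-invariants have untwisted coefficients.

Since $BG\to BG^+$ is acyclic, the first $k$-invariant extends over $BG^+$. So the first stage is pulled back from a principal fibration over $BG^+$. The map of total spaces is again acyclic, so we can continue. In the limit we obtain a homotopy pullback square with acyclic horizontal maps:
$$\begin{array}{ccc}Z&\longrightarrow&Z'\\ \downarrow&&\downarrow\\ BG&\longrightarrow&BG^+.\end{array}$$

The groups $\pi_1Z'$ and $\pi_1\mathcal Y$ are solvable, so they contain no non-trivial perfect subgroups. By the universal property of acyclic maps, the composite $\mathcal M\to Z\to Z'$ extends to a map $i'\colon\mathcal E\to Z'$. Likewise $\beta$ extends to $\beta'\colon Z'\to\mathcal Y$. By (P1), we have $\beta'i'\equiv q$.

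Let $\bar\rho$ be the composite of $i'$ with $Z'\to BG^+$. If $\bar\rho x$ is null-homotopic, it lifts to $BG$. The pullback square then lifts $i'x$ to a map $z\colon\Sigma X\to Z$, and $\beta z\simeq\beta'i'x\simeq qx$. ∎

### The signature

A local system $H$ of non-degenerate real $(-1)^n$-symmetric forms has a class $\xi(H)$ in complex $K$-theory. For even $n$ it is $(H^+-H^-)\otimes\mathbb C$, where $H^\pm$ are maximal definite subbundles. For odd $n$ it is $\overline H-H$, formed using a compatible complex structure. This defines a map $\xi\colon BG^+\to BU$.

We use the family signature theorem in the following form [R, Theorems 3.1 and 3.2].

**(FS)** *Over a finite complex, the class $\sigma$ of a bundle with odd-dimensional fibres is zero. For $2n$-dimensional fibres it is $\frac12r(b^n\psi^2\xi(H))$. Here $H$ is the middle cohomology local system, $b$ is the Bott class, $\psi^2$ is the Adams operation, and $r$ is realification.*

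Since $\bar\xi=(-1)^n\xi$, the complexification of the latter class is $b^n\psi^2\xi(H)$.

For our bundles with closed fibre $M_g\cup-M_0$, the subspace $H_n(M_0;\mathbb R)$ is invariant and isotropic. Its orthogonal complement modulo itself is $H_g\otimes\mathbb R$. Hyperbolic summands contribute nothing to $\xi$. So (FS) and the acyclicity of $a$ give
$$(\sigma q)\otimes\mathbb C\ \equiv\ b^n\psi^2\xi\bar\rho \tag{4.1}$$
on $\mathcal E$, with $2$ inverted.

Let $\iota$ denote both orientation reversal on $\mathbf{MTSO}(2n)$ and the involution of $BG^+$ that negates the form.

**Lemma 4.2.** *Let $X$ be a finite pointed complex, and invert $2$ in all groups of homotopy classes.*

1. *The map $q_*$ takes the $(-1)$-eigenspace of $\iota$ on $[\Sigma X,\mathcal E]$ isomorphically onto $[\Sigma X,\mathcal Y]$.*
2. *The homomorphism $\bar\rho_*\colon[\Sigma X,\mathcal E]\to[\Sigma X,BG^+]$ commutes with $\iota$.*
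3. *The homomorphism $\xi_*$ is injective on the $(-1)$-eigenspace of $[\Sigma X,BG^+]$.*

*Proof.* (1) We have $H^*(BSO(2n);\Lambda)=\Lambda[p_1,\dots,p_{n-1},e]$. Restriction identifies $H^*(BSO(2n+1);\Lambda)$ with the subring $\Lambda[p_1,\dots,p_{n-1},e^2]$. Orientation reversal negates both the Euler class $e$ and the Thom class. So $q^*$ is an isomorphism onto the $(-1)$-eigenspace in spectrum cohomology. Hence $q$ restricts to an equivalence on the summand of $\mathbf{MTSO}(2n)[\frac12]$ cut out by $(1-\iota)/2$.

(2) Both $Q\times I$ and $W_{g,1}$ have orientation-reversing diffeomorphisms, so $M_g$ has one too. Conjugation by it induces a self-map of $B\mathrm{Diff}_\partial(M_g)$. This map reverses the fibre orientation and negates the intersection form. Therefore $\bar\rho\iota a$ and $\iota\bar\rho a$ agree on each $B\mathrm{Diff}_\partial(M_g)$, as maps to $BG^+[\frac12]$. It follows that $\bar\rho\iota\equiv\iota\bar\rho$ on $\mathcal E[\frac12]$.

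(3) This follows from known results in hermitian $K$-theory; for the symplectic case see also [FGV, §3]. By [HS, Theorem A] and the main theorem of [C, II], the Grothendieck–Witt spaces in question come from spectra in a natural fibre sequence
$$K(R)_{hC_2}\to GW(R)\to L(R).$$
After inverting $2$, negating forms acts by $+1$ on the homotopy groups of the first term and by $-1$ on those of the last. So the $(-1)$-eigenspace of $GW_*(R)[\frac12]$ is $L_*(R)[\frac12]$.

The map $L_*(\mathbb Z)[\frac12]\to L_*(\mathbb R)[\frac12]$ is an isomorphism; see [C, III] for the variants of $L$-theory that occur here. Moreover, passing from the discrete ring $\mathbb R$ to the topological ring $\mathbb R$ does not change the $L$-theory term [LNS, Proposition 3.2]. The skew-symmetric case of this statement follows by a shift of degree $2$.

Consequently the map from $BG^+$ to the classifying space of the corresponding stable real Lie group is an equivalence on the $(-1)$-summands, away from $2$. For even $n$, that classifying space is $BO\times BO$. The involution swaps the factors, and $\xi(v,-v)=2v\otimes\mathbb C$. For odd $n$ it is $BU$. The involution is complex conjugation, and $\xi(v)=-2v$ when $\bar v=-v$. Both maps are injective after inverting $2$. ∎

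**Proposition 4.3.** *Let $X$ be a finite connected pointed complex, and let $y\colon X\to\mathcal X$ satisfy $\sigma y=0$. Then $y\colon X\to\mathcal X[\frac12]$ lifts to $(\Omega_0Z)[\frac12]$ along $\Omega\beta$.*

*Proof.* Regard $y$ as an element of $[\Sigma X,\mathcal Y]$. By Lemma 4.2(1), there is an $x\in[\Sigma X,\mathcal E][\frac12]$ with $q_*x=y$ and $\iota x=-x$.

The operation $\psi^2$ is bijective on $K^0(\Sigma X)[\frac12]$. So (4.1) and the assumption $\sigma y=0$ give $\xi_*\bar\rho_*x=0$. By parts (2) and (3) of Lemma 4.2, it follows that $\bar\rho_*x=0$.

Clearing denominators, we find $N$ and an actual map $x'\colon\Sigma X\to\mathcal E$ with $q_*x'=2^Ny$ and $\bar\rho_*x'=0$. By Lemma 4.1, the map $2^Ny\colon X\to\mathcal X$ lifts to $\Omega_0Z$.

The $2^N$th power map is a self-equivalence of both $(\Omega_0Z)[\frac12]$ and $\mathcal X[\frac12]$, and it commutes with $\Omega\beta$. Hence $y$ itself lifts after inverting $2$. ∎

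## 5. Proofs of the main results

### Proof of Theorem B

For any bundle, $\sigma\bar\alpha_\pi$ is null-homotopic by (FS). So $\bar\alpha_\pi$ lifts to the homotopy fibre of $\sigma$. Translating the lift on each component of $B$ gives a lift to $\mathcal F$. This proves necessity.

Conversely, a class in $h_*(\mathcal F)$ is carried by a finite connected complex. Inverting $2$ in a simple space does not change its $h_*$-homology. So by Proposition 4.3, the image of the class in $h_*(\mathcal X)$ comes from $h_*(\Omega_0Z)$.

By Proposition 3.3 and (3.2) with $g=0$, it then comes from $h_*(B\mathrm{Diff}_\partial(C))$ for some $C\in\mathcal D_0$. There it is carried by a finite complex. A finite complex is a homotopy retract of a closed oriented manifold $B$, namely the double of a regular neighbourhood in Euclidean space.

We thus obtain a smooth $C$-bundle over $B$ with trivialised boundary. By (P2), closing it up with any fixed manifold $A$ gives a bundle that realises the class.

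It remains to choose $A$. Start with the disjoint union of $-(M_0\times I)$ and a closed manifold, chosen so that $C\cup A$ lies in the bordism class $f$. By surgery below the middle dimension in the interior of $A$, make the Gauss map $A\to BSO$ $n$-connected [W, Chapter 1].

Let $M\subset A$ be the union of the handles of index at most $n$ in a handle decomposition of $A$. Then $(A,M)$, $(M,\partial M)$ and the Gauss map of $M$ are all $n$-connected.

The inclusion $M_0\to\partial C=\partial(M_0\times I)$ is an isomorphism on homotopy groups below degree $n$. Since $C\in\mathcal D_0$, the pair $(C,\partial C)$ is $(n-1)$-connected. Hence $(C\cup A,M)$ is $(n-1)$-connected, and so is $(E,B\times M)$. In particular the fibre $C\cup A$ is simply connected. ∎

### Proof of Theorem A

Every $\bar\alpha_\pi$ lifts to $\mathcal F$, so a detected class $c$ has $j^*c\ne0$.

Conversely, suppose that $0\ne j^*c\in H^m(\mathcal F;k)$. Put $k^\vee=\operatorname{Hom}(k,\mathbb Q/\mathbb Z)$, which is a $\Lambda$-module. The simple space $\mathcal F[\frac12]$ has finitely generated homotopy groups over $\Lambda$, and hence finitely generated homology groups over $\Lambda$. Therefore
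$$H_m(\mathcal F;k^\vee)\cong\operatorname{Hom}\big(H^m(\mathcal F;k),\mathbb Q/\mathbb Z\big).$$
Choose $w\in H_m(\mathcal F;k^\vee)$ with $\langle j^*c,w\rangle\ne0$. By Theorem B, we have $j_*w=(\bar\alpha_\pi)_*z$ for a bundle with the required properties. Then
$$\langle\bar\alpha_\pi^*c,z\rangle=\langle j^*c,w\rangle\ne0.\qquad∎$$

### Proof of Corollary C

Use coefficients in $\mathbb F_p$. By Theorem A, the undetected classes form the ideal $\ker j^*$.

The fibre $\Phi$ of the infinite loop map $j$ is a union of components of $\Omega^{\infty+d+1}KO[\frac12]$. The group $\pi_0\Phi$ is a finitely generated subgroup of $\Lambda$, so it is $0$ or $\mathbb Z$. The base component of $\Phi$ is an infinite loop factor of $BU[\frac12]$.

Let $\mathcal A$ be the Hopf kernel of $H_*(\Phi)\to H_*(\mathcal F)$. By Borel's structure theorem, $\mathcal A$ is the tensor product of $\mathbb F_p[\pi_0\Phi]$ and a polynomial algebra on generators of even degree. Also, $H_*(\mathcal F)$ is free over the image of $H_*(\Phi)$ [MM].

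The multiplicative bar spectral sequence converging to $H_*(\mathcal X)$ therefore has
$$E^2=\operatorname{Tor}^{H_*(\Phi)}(H_*(\mathcal F),\mathbb F_p)\cong\big(H_*(\mathcal F)\otimes_{H_*(\Phi)}\mathbb F_p\big)\otimes\operatorname{Tor}^{\mathcal A}(\mathbb F_p,\mathbb F_p).$$
The last factor is an exterior algebra on classes of filtration $1$ and odd total degree. So the spectral sequence collapses, and $H_*(\mathcal X)$ is generated as an algebra by the image of $j_*$ and classes of odd degree.

An even-degree primitive class in $\ker j^*$ vanishes on these generators and on decomposables, so it is zero.

The Hopf cokernel of $j_*$ is generated by odd-degree classes, so it is an exterior Hopf algebra. Its dual is the Hopf kernel of $j^*$, which is therefore exterior on odd-degree primitive classes. These classes generate the ideal $\ker j^*$ [MM]. ∎

### Proof of Corollary D

Over a stably parallelisable base, the tangent bundle of the total space is stably isomorphic to the vertical tangent bundle. The signature of the total space is zero by (FS). So the first condition implies the second.

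Under the second condition, the Pontryagin–Thom construction gives an element $y\in\pi_m\mathbf{MTSO}(d)$ which maps to $2^Ne$ and has $\sigma y=0$. Apply Theorem B to framed bordism with $2$ inverted. It shows that a $2$-power multiple of $[S^m,y]\in\Omega_m^{\mathrm{fr}}(\mathcal X)$ equals $[B,\bar\alpha_\pi]$, for a bundle $E\to B$ over a closed stably framed $m$-manifold. In particular $B$ is null-bordant.

If $F$ is the fibre, the composite
$$\Omega_m^{\mathrm{fr}}(\mathcal X)\to\pi_m\mathbf{MTSO}(d)\to\Omega^{SO}_{m+d}$$
sends $[B,\bar\alpha_\pi]$ to $[E]-[B][F]=[E]$. It sends $[S^m,y]$ to $2^Ne$. This proves the first condition. ∎
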